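\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\kb}{\bar k}
\newcommand{\KK}{\mathbb K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\pH}{{}^{p}\!H}
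\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\ggeom}{G_{\mathrm{geom}}}
\newcommand{\garith}{G_{\mathrm{arith}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\IC}{IC}
\title[The Casimir operator and large monodromy]{The Casimir Operator and Large Monodromy for Character Sums on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(G\) be a connected commutative algebraic group of dimension \(d\) over a finite field, let \(X\subset G\) be a curve whose differences generate \(G\), and let \(t\) be the trace function of a geometrically irreducible pure sheaf on \(X\) that is invariant under no nonzero translation. As \(\chi\) runs over the characters of \(G\), the distribution of the sums \(\sum_x t(x)\chi(x)\) is governed by a Tannakian monodromy group. We prove that for \(d\ge3\), in every characteristic and with no further hypothesis on the curve or the sheaf, this group is finite modulo scalars or contains \(\mathrm{SL}_N\), \(\mathrm{SO}_N\) or \(\mathrm{Sp}_N\). The second alternative always holds if \(G\) is not unipotent. The bound \(d\ge3\) is sharp. We also prove the Katz--Sarnak equidistribution law for the twists of an arbitrary geometrically irreducible pure Galois representation by the ray class characters of a modulus on a curve, uniformly as \(q\to\infty\), whenever the generalized Jacobian is not unipotent and has dimension at least two. In particular, the Keating--Rudnick formula for the variance of primes in progressions in \(\mathbb F_q[t]\) holds for every modulus of degree at least two, squarefree or not. The main idea is to view the Casimir operator of the monodromy group as a correspondence on \(X\times X\), and to show that the infinitesimal braid relation kills all its unexpected components.
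\end{abstract}
\maketitle

\section{Introduction}

\subsection{The families and the results}
Let \(k=\mathbb F_q\) have characteristic \(p\), and let \(k_n\subset\kb\) be its extension of degree \(n\). Let \(G\) be a connected commutative algebraic group of dimension \(d\) over \(k\), written additively, and let \(\widehat G(k_n)\) be the character group of \(G(k_n)\). Let \(M\) be a geometrically simple perverse sheaf on \(G\), pure of weight zero, whose support is a curve \(X\). If \(\varphi:U\to X\) is the normalisation, then \(M=\varphi_*\cF[1](\frac12)\) for a geometrically irreducible middle extension sheaf \(\cF\) of weight zero on \(U\). We study the sums
\begin{equation}\label{eq:family}
\widehat M(\chi)=-q^{-n/2}\sum_{x\in U(k_n)}t_{\cF}(x)\,\chi(\varphi(x)),\qquad\chi\in\widehat G(k_n).
\end{equation}
\emph{We always assume that \(X-X\) generates \(G\)}, so that \(d\) is the true number of parameters. Examples are the mixed sums
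\begin{equation}\label{eq:mixed}
\sum_x t_{\cF}(x)\,\chi_1(f_1(x))\cdots\chi_a(f_a(x))\,\psi\bigl(u_1g_1(x)+\dots+u_bg_b(x)\bigr)
\end{equation}
with parameters \(\chi_i\) and \(u_j\), and the sums attached to twists of a Galois representation by ray class characters.

Forey, Fres\'an and Kowalski \cite{FFK}, extending work of Katz \cite{KatzMellin}, attach to \(M\) a vector space \(V\) of some dimension \(N\) and a reductive group \(H=\ggeom(M)\subseteq\GL(V)\). For almost all \(\chi\) the sum \eqref{eq:family} is the trace of a conjugacy class \(\Theta_\chi\) of \(\mathrm U(N)\), and \(H\) controls the distribution of these classes. We assume \(N\ge1\), since otherwise almost all the sums vanish. The problem is to determine \(H\). So far this has been done family by family, or under hypotheses on the additive relations among the points of \(X\).

Two symmetries must be taken into account. Let \(\delta_h\) be the skyscraper sheaf at \(h\), so that \(\delta_h*M\) is a translate of \(M\), and let \(M^\vee\) be the pull-back of the Verdier dual of \(M\) by \(-1\). We call \(M\) \emph{aperiodic} if \(\delta_h*M\not\cong M\) geometrically for all \(h\ne0\) in \(G(\kb)\). The general case descends to this one along an isogeny (Remark~\ref{rem:periodic}). We call \(M\) \emph{symmetric} if \(M\cong\delta_c*M^\vee\) geometrically for some \(c\), which forces \(X=c-X\). In that case \(H\) preserves up to scalars a nondegenerate bilinear form \(B\) on \(V\). Put
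\[
S(M)=\begin{cases}
\SL(V),& M\text{ not symmetric},\\
\SO(V,B),& M\text{ symmetric, }B\text{ symmetric},\\
\Sp(V,B),& M\text{ symmetric, }B\text{ alternating}.
\end{cases}
\]

\begin{theoremA}[Theorem~\ref{thm:alternative}]
Let \(d\ge3\) and let \(M\) be aperiodic. Then \(H\) is finite modulo scalars or contains \(S(M)\).
\end{theoremA}

\begin{theoremB}[Theorems~\ref{thm:lie} and~\ref{thm:vector}]
Let \(d\ge3\) and let \(M\) be aperiodic. Then \(H\supseteq S(M)\) in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(G\) is not unipotent;
\item \(G=\mathbb G_a^d\), the curve \(X\) has degree \(D\), and \(p>\max(D^2,2N+1)\).
\end{enumerate}
\end{theoremB}

Theorems~A and~B(i) impose no condition on \(p\), on the singularities of \(X\), or on the rank or ramification of \(\cF\). When \(H\supseteq\SL(V)\), the classes \(\Theta_\chi\) become equidistributed in \(\mathrm{PU}(N)\) as \(n\to\infty\) (Proposition~\ref{prop:vertical}). Theorem~A fails for \(d=2\), where \(G_2\) occurs, and finite groups do occur for \(G=\mathbb G_a^3\); see Section~\ref{sec:examples}. We do not classify the finite cases.

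For a curve in a generalized Jacobian we can also treat \(d=2\), and the equidistribution is uniform in all the data. Let \(C\) be a smooth projective geometrically connected curve of genus \(g\) over \(k\). Let \(\fm=\sum m_x[x]\) be an effective divisor with \(\deg\fm\ne1\), and let \(J\) be the generalized Jacobian, of dimension \(d=g+\max(\deg\fm-1,0)\). (A modulus of degree one gives the same group as \(\fm=0\).) We fix a ray class \(\mathfrak d\) of degree one and identify \(\widehat J(k)\) with the ray class characters modulo \(\fm\) that are trivial on \(\mathfrak d\). For a finitely ramified \(\ell\)-adic representation \(\rho\) of rank \(r\) of the Galois group of \(k(C)\), put
\begin{equation}\label{eq:N}
N(\rho)=r(2g-2)+\sum_{x\notin\fm}a_x(\rho)+\sum_{x\in\fm}\sum_{j=1}^r\max(m_x,\lambda_{x,j}+1).
\end{equation}
Here \(x\) runs over \(C(\kb)\), \(a_x\) is the Artin conductor, and the \(\lambda_{x,j}\) are the breaks of \(\rho\) at \(x\).

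\begin{theoremC}[Lemma~\ref{lem:good}, Propositions~\ref{prop:jac} and~\ref{prop:uniform}]
Suppose that \(d\ge2\) and that \(J\) is not unipotent. Let \(\rho_1,\dots,\rho_s\) be geometrically irreducible, pairwise geometrically non-isomorphic and pure of weight zero, and put \(N_i=N(\rho_i)\). Let \(\mathsf c\) bound \(s\), \(g\), \(\deg\fm\), the ranks of the \(\rho_i\) and the degrees of their conductors.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For \(\chi\) in a subset \(\cX\subseteq\widehat J(k)\) of density \(1-O_{\mathsf c}(q^{-1})\), the complete \(L\)-functions are \(L(\rho_i\otimes\chi,T)=\det(1-q^{1/2}T\Theta_{i,\chi})\) with \(\Theta_{i,\chi}\in\mathrm U(N_i)\).
\item Suppose that \(\deg\fm\ge3\), or that \(C\) is non-hyperelliptic of genus at least \(3\). Then for every irreducible representation \(\Lambda\) of \(\prod_i\mathrm U(N_i)\) of dimension greater than one,
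\[
\frac1{|J(k)|}\sum_{\chi\in\cX}\Tr\Lambda(\Theta_{1,\chi},\dots,\Theta_{s,\chi})=O_{\mathsf c,\Lambda}(q^{-1/2}).
\]
Hence the tuples \((\Theta_{i,\chi})_i\) become equidistributed in \(\prod_i\mathrm{PU}(N_i)\) along any sequence of such data with \(\mathsf c\) and the \(N_i\) fixed and \(q\to\infty\).
\end{enumerate}
\end{theoremC}

For the pairs \((C,\fm)\) not covered by (ii), orthogonal and symplectic laws also occur; they are given for \(s=1\) in Theorem~\ref{thm:hyper}. The group \(J\) is unipotent only when \(g=0\) and \(\fm\) is supported at a single rational point. That case was treated by Katz \cite{KatzWitt} and, for general \(\rho\) and \(d\ge4\), by Sawin \cite{Sawin}.

Now let \(C=\mathbb P^1\). Define \(\Lambda_\rho(P^j)=\deg(P)\Tr(\Fr_P^j\mid\rho^{I_P})\) for monic irreducible \(P\in k[t]\) and \(j\ge1\), and \(\Lambda_\rho(f)=0\) for all other monic \(f\). Given \(Q\in k[t]\) and \(\nu\ge1\), let \(\Psi(A)\) be the sum of \(\Lambda_\rho(f)\) over the monic \(f\equiv A\bmod Q\) of degree \(\nu\). Let \(\overline\Psi\) be its mean over \(A\in(k[t]/Q)^\times\).

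\begin{corollaryD}[Section~\ref{subsec:variance}]
Let \(Q\) be any polynomial of degree at least \(2\), and put \(\fm=(Q)_0+[\infty]\). Let \(\rho\) be geometrically irreducible, pure of weight zero, and not geometrically isomorphic to a nontrivial Dirichlet character modulo \(Q\). Then
\[
\sum_{A\in(k[t]/Q)^\times}|\Psi(A)-\overline\Psi|^2=q^\nu\Bigl(\min\bigl(\nu,N(\rho)\bigr)+O_{\mathsf c,\nu}(q^{-1/2})\Bigr).
\]
For the usual von Mangoldt function, \(N(\rho)=\deg Q-1\).
\end{corollaryD}

For trivial \(\rho\) and squarefree \(Q\), this is the function field form of Hooley's conjecture proved by Keating and Rudnick \cite{KR}.

\subsection{Strategy}
There are three ingredients.

\emph{The Casimir operator.} Larsen's alternative \cite{KatzLarsen} identifies \(H\), up to the finite case, when the fourth moment \(\dim\End_H(V\otimes V)\) is \(2\), or \(3\) in the self-dual case. An element of this algebra is essentially a matrix indexed by the generic solutions of \(x+y=x'+y'\) on \(X\). The criterion therefore applies when this equation has only the obvious generic solutions. For a general curve there may be others, which we call exotic. We do not try to count them. We consider a single element of \(\End_H(V\otimes V)\), the Casimir operator \(\Omega\) of \(\operatorname{Lie}H\), which satisfies
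\[
[\Omega_{12},\Omega_{13}+\Omega_{23}]=0.
\]
For \(d\ge3\) this becomes an identity between finite correspondences on \(X^3\). A composite of two exotic entries in \(\Omega_{12}\Omega_{13}\) has a pattern of algebraic dependences which the other three products cannot produce. It must therefore vanish, and it follows that \(\Omega\) has no exotic entries. This determines \(\operatorname{Lie}H\) modulo scalars.

\emph{Galois conjugation.} If a perverse sheaf has finite monodromy group, almost all its Fourier coefficients lie in one cyclotomic field. Conjugating them shows that its support is stable under multiplication by many integers. This is impossible for the closure of \(X-X\) in the situations of Theorem~B.

\emph{Uniformity.} In Theorem~C, a Weyl sum over \(k_n\) is essentially a sum of boundedly many \(n\)-th powers. An estimate as \(n\to\infty\) with an uncontrolled constant bounds each of these powers, and so gives a uniform estimate for \(n=1\).

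\subsection{Foundational inputs}
We write \(\cL_\chi\) for the character sheaf of \(\chi\), and \(\widehat K(\chi)=\sum_{g\in G(k_n)}t_K(g)\chi(g)\) for a complex \(K\). A set of characters is \emph{generic} if it omits \(O(q^{n(d-1)})\) elements of \(\widehat G(k_n)\). We use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item The formalism of perverse sheaves and weights \cite{BBD,Deligne}, including the weight filtration and the geometric semisimplicity of pure perverse sheaves. In particular, let \(\cL,\cL'\) be lisse and pure of weight \(-m\) on a smooth geometrically connected variety \(Y\) of dimension \(m\). Then
\[
\sum_{y\in Y(k_n)}t_{\cL}(y)\overline{t_{\cL'}(y)}=\sum_{i=1}^\mu\beta_i^n+O(q^{-n/2}),\qquad|\beta_i|=1,
\]
where \(\mu\) is the dimension of the space of geometric morphisms \(\cL\to\cL'\).
\item Stratified generic vanishing \cite[Theorem~1 and Chapters~1--2]{FFK}. For \(P\) perverse on \(G\) and generic \(\chi\), the groups \(H^i_c(G_{\kb},P\otimes\cL_\chi)\) and \(H^i(G_{\kb},P\otimes\cL_\chi)\) agree, and they vanish for \(i\ne0\). For \(i\ge1\), the group \(H^i_c\) is nonzero for only \(O(q^{n(d-i)})\) characters of \(G(k_n)\). The dimensions of all the \(H^i_c\) are bounded independently of \(n\) and \(\chi\).
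\item The Tannakian formalism \cite[Chapter~3]{FFK}. A complex is \emph{negligible} if the cohomology of its generic twists vanishes, or equivalently if this holds for each of its perverse constituents. Perverse sheaves modulo negligible ones form a neutral Tannakian category, both over \(k\) and over \(\kb\). The tensor product is induced by the convolution \(*_!\), the unit is \(\delta_0\), the dual of \(P\) is \(P^\vee\), and the dimension of \(P\) is the generic dimension of \(H^0_c\). A semisimple \(P\) which is pure of weight zero generates a semisimple category whose objects are represented by pure perverse sheaves of weight zero. Its groups \(\ggeom(P)\subseteq\garith(P)\) are reductive, and the first is normal in the second with commutative quotient.
\item If the Frobenius eigenvalues of a sheaf on a variety over \(k\) are algebraic, then all its Frobenius traces lie in one number field \cite[Th\'eor\`eme 3.1]{DeligneFin}.
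\item A finite subgroup of \(\GL_N(\mathbb C)\) has a normal abelian Sylow \(p\)-subgroup if \(p>2N+1\) \cite{FT}. This is used only for Theorem~B(ii).
\item Generalized Jacobians and geometric class field theory \cite{Serre}, and the Betti number bounds of \cite[Sections~6--7]{QST}, recalled in the proof of Proposition~\ref{prop:uniform}. These are used only in Section~\ref{sec:ray}.
\end{enumerate}
The classification of finite simple groups is not used.

\subsection{Relation to other work}
The closest earlier work is \cite{FFK}, where Larsen's alternative is applied to sheaves supported on Sidon sets, that is, on subvarieties where \(x+y=x'+y'\) has only trivial solutions. Curves in generalized Jacobians are Sidon sets or symmetric variants of them \cite{FFKSidon}. Under the stronger \(4\)-Sidon condition, the finite alternative can be excluded by the theorem of Guralnick and Tiep \cite{GT}, and this gives another route to the group in Theorem~C for large moduli. Theorems~A and~B need no condition of Sidon type.

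On vector groups, Katz and Tiep \cite{KT} determine the monodromy of many multi-parameter families of polynomial sums, including finite cases. In characteristic zero, Javanpeykar, Kr\"amer, Lehn and Maculan \cite{JKLM} prove that the Tannaka groups of constant sheaves on many smooth subvarieties of abelian varieties are large. Podelski \cite{Podelski} treats the Brill--Noether theory of nodal curves by Larsen's alternative. Finite Tannakian groups and component groups on tori and abelian varieties are studied in \cite{KatzMellin,FFK,Weissauer}; Section~\ref{sec:finite} has the same purpose for general \(G\). The braid relation for the Casimir operator is classical in the theory of the Knizhnik--Zamolodchikov equation \cite{Kohno}. We do not know of an earlier use of it to compute these groups.

For \(C=\mathbb P^1\) and squarefree moduli, equidistribution is due to Katz \cite{KatzKR} for trivial \(\rho\). It was extended to other \(\rho\) under local hypotheses by Hall, Keating and Roditty-Gershon \cite{HKR}, whose results were strengthened in \cite{FFK}. Constant coefficients on two-dimensional generalized Jacobians are treated, under additional hypotheses, in \cite{FFKW}. Zurbuchen \cite{Zurbuchen} proves equidistribution in the Tannakian group for every \(G\), and Bah and Shuddhodan \cite{BS} prove a uniform version on \(\mathbb G_m^d\). Both of these theorems take the group as an input.

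\subsection{Conventions}
We fix a prime \(\ell\ne p\) and an isomorphism \(\iota:\Qlb\to\mathbb C\), and we define half Tate twists by the positive square root of \(q\). Purity is required for every such isomorphism, so Frobenius eigenvalues are algebraic. Over \(\kb\) we only consider perverse sheaves whose constituents are defined over a finite extension of \(k\). For a function \(f\) on \(G(k_n)\) we put \(\|f\|^2=\sum_g|f(g)|^2\). Multiplication by \(a\) on \(G\) is denoted \([a]\), and \(\Stab(Y)\) is the group of translations preserving \(Y\). Before Section~\ref{subsec:jac}, implied constants may depend on all the data except \(n\) and \(\chi\).

\section{Averages over characters}

\begin{lemma}\label{lem:average}
Let \(P\) be perverse and pure of weight zero, and let \(\cX\) be generic. Then
\[
\frac1{|G(k_n)|}\sum_{\chi\in\cX(k_n)}\widehat P(\chi)=\Tr\bigl(\Fr^n\mid\cH^0(P)_0\bigr)+O(q^{-n/2}).
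\]
The space \(\cH^0(P)_0\) is the multiplicity space of \(\delta_0\) in \(P\) over \(\kb\), that is, the space of \(\ggeom(P)\)-invariants.
\end{lemma}

\begin{proof}
The average over all characters is \(t_P(0)\), and \(\cH^i(P)_0\) has weights at most \(i\). If \(i\) is the top degree in which \(H^i_c(G_{\kb},P\otimes\cL_\chi)\ne0\), then \(\widehat P(\chi)=O(q^{ni/2})\). By (F2), the characters with a given \(i\ge1\) contribute \(O(q^{-ni/2})\) to the average, and those outside \(\cX\) with \(i\le0\) contribute \(O(q^{-n})\). The last assertion follows from geometric semisimplicity, since \(\cH^0\) vanishes for a simple perverse sheaf with support of positive dimension.
\end{proof}

\begin{lemma}\label{lem:mass}
Let \(P\) be geometrically simple and pure of weight zero, with support \(Y\). As \(n\to\infty\):
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\|t_P\|^2\to1\), and the contribution of any proper closed subset of \(Y\) tends to \(0\);
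\item if \(P\) is not negligible and \(\cX\) is generic, then \(|G(k_n)|^{-1}\sum_{\chi\notin\cX(k_n)}|\widehat P(\chi)|^2\to0\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply (F1) on a dense smooth open subset of \(Y\). Stratify the complement finely enough that, on a stratum of dimension \(m<\dim Y\), the stalks of \(P\) lie in degrees at most \(-m-1\). There \(|t_P|^2=O(q^{-n(m+1)})\).

(ii) For generic \(\chi\), the number \(|\widehat P(\chi)|^2\) is the Fourier coefficient of the pure object representing \(P*P^\vee\). This object contains \(\delta_0\) exactly once, with trivial Frobenius action. By Lemma~\ref{lem:average}, the contribution of a generic subset of \(\cX\) to the average of \(|\widehat P|^2\) tends to \(1\). By (i) and Plancherel's formula, so does the whole average.
\end{proof}

We now return to the sheaf \(M\) of the introduction. Call \(\chi\) \emph{exceptional} if \(\cF\otimes\varphi^*\cL_\chi\) is geometrically constant.

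\begin{lemma}\label{lem:exceptional}
The number of exceptional characters of \(G(k_n)\) is bounded, and \(\widehat M(\chi)=O(q^{n/2})\) for these. For all other characters, \(R\Gamma_c(G_{\kb},M\otimes\cL_\chi)\) is concentrated in degree zero and \(\widehat M(\chi)=O(1)\).
\end{lemma}

\begin{proof}
A nonconstant irreducible middle extension sheaf on a curve has no \(H^0_c\) and no \(H^2_c\). Together with (F2) and the weight bounds, this gives the estimates. A quotient of two exceptional characters is trivial on the subgroup generated by the differences \(\varphi(x)-\varphi(y)\) with \(x,y\in U(k_n)\). For some \(j\), the sum of \(j\) such differences defines a dominant map \(U^{2j}\to G\). By the Lang--Weil estimate, the image of \(U^{2j}(k_n)\) has \(\gg q^{nd}\) elements for large \(n\). So the subgroup has bounded index.
\end{proof}

\section{The Casimir operator}\label{sec:casimir}

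In this section \(d\ge2\) and \(M\) is aperiodic. The group \(\Stab(X)\) is finite, since otherwise \(X\) would be a coset of a one-dimensional subgroup. Let \(Y_j\) be the closure of the image of the sum map \(s_j:U^j\to G\). If \(\dim Y_{j+1}=\dim Y_j\), then \(Y_j+x\) is independent of \(x\in X\), so \(Y_j=G\). Hence \(\dim Y_j=j\) for \(j\le d\), and \(s_j\) is then generically finite onto \(Y_j\). In the same way, the closure \(Y^-\) of \(X-X\) is a surface.

\subsection{The convolution square}

\begin{lemma}\label{lem:square}
Let \(M'\) be geometrically simple and pure of weight zero, with support \(X'=\pm X\). Let \(Y\) be the closure of \(X+X'\), let \(K=M*_!M'\), and let \(\cQ\) be the weight-zero quotient of \(\pH^0(K)\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has \(K\in{}^pD^{\le0}\). The cone of \(K\to\cQ\) is negligible and is supported on a proper closed subset of \(Y\).
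\item Geometrically \(\cQ=\IC(\cE)\oplus\cQ_0\), where \(\cE\) is the restriction of \(\cH^{-2}(K)\) to a small dense open subset of \(Y\). Either \(\cQ_0=0\), or \(\cQ_0=\delta_c\) and \(M\cong\delta_c*M'^\vee\).
\end{enumerate}
\end{lemma}

\begin{proof}
We have \(K=Rs_!(\cF\boxtimes\cF')[2](1)\) for a map \(s:U\times U\to G\). The fibre over \(c\) is finite unless \(X=c-X'\). This happens for finitely many \(c\), and the fibre is then a curve. So \(K\) lies in degrees \(-2,-1,0\), and \(\cH^{-1}(K)\) and \(\cH^0(K)\) are punctual. Thus \(K\in{}^pD^{\le0}\), with weights at most zero.

By (F3), the sheaves \(\pH^i(K)\) with \(i\ne0\) and the constituents of \(\pH^0(K)\) of negative weight are negligible. Over a dense open subset of \(Y\) the map \(s\) is finite, and \(K\) is perverse and pure there. This proves (i).

The sheaf \(\cQ\) is geometrically semisimple, and its summands with support \(Y\) make up \(\IC(\cE)\). Let \(P\) be a direct summand whose support has dimension \(j\). The fibre of \(K\to P\) lies in \({}^pD^{\le0}\), so \(\cH^{-j}(K)\to\cH^{-j}(P)\) is surjective outside a subset of dimension less than \(j\). This excludes \(j=1\). For \(j=0\), it bounds the multiplicity of \(\delta_c\) by
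\[
\dim\cH^0(K)_c=\dim H^2_c(s^{-1}(c),\cF\boxtimes\cF')=\dim\Hom(M,\delta_c*M'^\vee)\le1.
\]
By aperiodicity, this dimension is nonzero for at most one \(c\).
\end{proof}

\subsection{Endomorphisms as matrices}
For \(j\le d\) put \(K_j=M*_!\cdots*_!M\), with \(j\) factors. Let \(\cE_j\) be the lisse sheaf \(\cH^{-j}(K_j)\) on a small dense smooth open subset of \(Y_j\). It is pure, hence geometrically semisimple. In the rest of this section, endomorphisms are taken over \(\kb\).

Fix an algebraically closed field \(\KK\) of infinite transcendence degree over \(\kb\). Call a \(j\)-tuple of points of \(X(\KK)\) \emph{generic} if it has transcendence degree \(j\) over \(\kb\). The group \(\Aut(\KK/\kb)\) is transitive on generic \(j\)-tuples. For a generic point \(x\), let \(F_x\) be the stalk of \(\cF\) at the point above \(x\). An automorphism \(\sigma\) maps \(F_x\) to \(F_{\sigma x}\), and the stabiliser of \(x\) acts irreducibly on \(F_x\).

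If \(w\) is the sum of a generic \(j\)-tuple, then only finitely many \(j\)-tuples have sum \(w\). They are all generic and algebraic over \(w\), and
\[
(\cE_j)_w=\bigoplus_{x_1+\dots+x_j=w}F_{x_1}\otimes\cdots\otimes F_{x_j}.
\]
A \emph{quadruple} \((x,y;x',y')\) consists of two generic pairs with \(x+y=x'+y'\). An endomorphism \(\omega\) of \(\cE_2\) has an \emph{entry}
\[
\omega(x,y;x',y'):F_x\otimes F_y\longrightarrow F_{x'}\otimes F_{y'}
\]
at each quadruple, and the entries are equivariant under \(\Aut(\KK/\kb)\). We call a quadruple \emph{exotic} if every two of its four points form a generic pair. In that case all four points are algebraic over any two of them. We write \(\sw\) for the exchange of two tensor or convolution factors.

\begin{lemma}\label{lem:trivial}
An endomorphism of \(\cE_2\) whose entries at all exotic quadruples vanish is a linear combination of \(1\) and \(\sw\).
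\end{lemma}

\begin{proof}
Consider a quadruple which is not exotic. Suppose first that \(x'\) is algebraic over \(x\), and put \(h=x'-x\). The point \(y\) is generic over \(\kb(h)\), and \(y-h=y'\) lies on \(X\). So \(h\) lies in the finite group \(\Stab(X)\), and is defined over \(\kb\). The other cases are symmetric. Hence \((x',y')\) is \((x+h,y-h)\) or \((y+h,x-h)\) with \(h\in\Stab(X)(\kb)\).

Up to exchanging the factors, the entry at such a quadruple is a morphism at the generic point of \(X\times X\) from \(\cF\boxtimes\cF\) to the exterior product of the translates of \(\cF\) by \(h\) and \(-h\). By aperiodicity it vanishes if \(h\ne0\). If \(h=0\) it is a scalar by Schur's lemma, and this scalar is independent of \((x,y)\) by equivariance.
\end{proof}

\subsection{The convolution cube}

\begin{lemma}\label{lem:cube}
Let \(d\ge3\), and let \(\cP\) be a geometric constituent of \(\cE_3\) such that \(P=\IC(\cP)\) is negligible. Then \(\cP\) occurs in \(\cE_3\) with multiplicity one.
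\end{lemma}

\begin{proof}
By Frobenius reciprocity, the multiplicity is the dimension of the space of generic morphisms from \(s_3^*\cP\) to the irreducible sheaf \(\cF^{\boxtimes3}\). So it suffices to show that \(\cP\) has rank one. Suppose that it does not. Extend \(k\) so that \(P\) is defined over \(k\) and pure of weight zero. Let \(f=t_{K_3}\), and consider
\[
\Sigma_n=\sum_{g\in G(k_n)}f(g)\overline{t_P(g)}=\frac1{|G(k_n)|}\sum_\chi\widehat M(\chi)^3\,\overline{\widehat P(\chi)}.
\]

By Lemma~\ref{lem:exceptional} and Plancherel's formula, \(\|f\|^2=O(1+q^{n(3-d)})=O(1)\). By Lemma~\ref{lem:mass}(i) and Cauchy--Schwarz, the first sum changes by \(o(1)\) when restricted to a dense smooth open subset \(Y^\circ\) of \(Y_3\). So (F1) gives \(\Sigma_n=\sum_{i=1}^\mu\beta_i^n+o(1)\) with \(\mu\ge1\) and \(|\beta_i|=1\). In particular, \(\Sigma_n\) does not tend to zero.

Now consider the second sum. As \(P\) is negligible, \(\widehat P\) is supported on a proportion \(O(q^{-n})\) of the characters. By Cauchy--Schwarz, the non-exceptional characters contribute \(O(q^{-n/2}\|t_P\|)\). For every \(\chi\), the group \(H^i_c(G_{\kb},P\otimes\cL_\chi)\) vanishes for \(i>3\). For \(i=3\) it equals \(H^6_c(Y^\circ_{\kb},\cP\otimes\cL_\chi)\), which vanishes because \(\cP\) is irreducible of rank greater than one. Hence \(\widehat P(\chi)=O(q^n)\), and the exceptional characters contribute \(O(q^{n(5/2-d)})\). So \(\Sigma_n\to0\), a contradiction.
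\end{proof}

\subsection{The braid relation}
Let \(\fh\subseteq\End(V)\) be the Lie algebra of \(H\). The form \(\Tr(uv)\) is nondegenerate on \(\fh\), since it is negative definite on the Lie algebra of a maximal compact subgroup. Choose dual bases \((e_i)\) and \((e^i)\), and put
\[
\Omega=\sum_ie_i\otimes e^i\in\End_H(V\otimes V).
\]
Since \(\Omega\) commutes with each \(e_i\otimes1+1\otimes e_i\), on \(V^{\otimes3}\) we have
\begin{equation}\label{eq:braid}
[\Omega_{12},\Omega_{13}+\Omega_{23}]=0.
\end{equation}

Apply Lemma~\ref{lem:square} with \(M'=M\). The semisimple sheaf \(\cQ\) represents \(V\otimes V\), so \(\Omega\) is induced by an endomorphism \(\widetilde\Omega\) of \(\cQ\), which we take to be zero on the negligible summands. Let \(\omega\in\End(\cE_2)\) be its generic restriction.

For \(d\ge3\), let \(\omega_{12}\) be the endomorphism of \(\cE_3\) whose entry from \((x,y,z)\) to \((x',y',z')\) is \(\omega(x,y;x',y')\otimes1\) if \(z'=z\), and zero otherwise. Define \(\omega_{13}\) and \(\omega_{23}\) in the same way.

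\begin{proposition}\label{prop:braid}
If \(d\ge3\), then \([\omega_{12},\omega_{13}+\omega_{23}]=0\) in \(\End(\cE_3)\).
\end{proposition}

\begin{proof}
Consider the perverse sheaves on \(Y_3\) all of whose constituents are negligible \emph{and} have support different from \(Y_3\). They form a Serre subcategory. Let \(\mathcal A\) be the quotient by it of the category of perverse sheaves on \(Y_3\). There are two exact functors on \(\mathcal A\): passage to the quotient by all negligible sheaves, and passage to the generic stalk.

By Lemma~\ref{lem:square}(i), the cone of \(u:K_3=K_2*_!M\to\cQ*_!M\) is negligible and has support of dimension at most two. So \(\pH^0(u)\) is invertible in \(\mathcal A\), and \(\widetilde\Omega*1\) defines an endomorphism \(\theta_{12}\) of \(\pH^0(K_3)\) in \(\mathcal A\). Conjugating by permutations of the three factors gives \(\theta_{13}\) and \(\theta_{23}\). The first functor sends \(\theta_{ij}\) to \(\Omega_{ij}\), by the definition of the tensor structure. The second sends \(\theta_{ij}\) to \(\omega_{ij}\), by proper base change.

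By \eqref{eq:braid}, the image of \([\theta_{12},\theta_{13}+\theta_{23}]\) has only negligible constituents. Write \(\cE_3=\cE'\oplus\cE''\), where \(\cE''\) is the sum of the isotypic components with negligible intermediate extension. Each \(\omega_{ij}\) preserves both summands, and we have shown that \([\omega_{12},\omega_{13}+\omega_{23}]\) vanishes on \(\cE'\). By Lemma~\ref{lem:cube}, the algebra \(\End(\cE'')\) is commutative, so the commutator vanishes on \(\cE''\) as well.
\end{proof}

\begin{proposition}\label{prop:exotic}
If \(d\ge3\), then the entries of \(\omega\) at all exotic quadruples vanish.
\end{proposition}

\begin{proof}
\emph{A composite of two exotic entries vanishes.} Let \((x,y,z)\) be a generic triple. Let \((x,z;x',z')\) and \((x',y;x'',y')\) be exotic quadruples, with entries
\[
E:F_x\otimes F_z\to F_{x'}\otimes F_{z'},\qquad E':F_{x'}\otimes F_y\to F_{x''}\otimes F_{y'}.
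\]
We compute the entry from \((x,y,z)\) to \((x'',y',z')\) of each term of the identity
\[
\omega_{12}\omega_{13}+\omega_{12}\omega_{23}=\omega_{13}\omega_{12}+\omega_{23}\omega_{12}.
\]
\begin{enumerate}[label=(\alph*)]
\item For \(\omega_{12}\omega_{13}\), an intermediate triple has the form \((v,y,z')\) with \(v=x+z-z'=x'\). So the entry is \(E'_{12}E_{13}\).
\item For \(\omega_{12}\omega_{23}\), an intermediate triple has the form \((x,v,z')\), so \(z'\) is algebraic over \((y,z)\). But \(x\) is algebraic over \((z,z')\), hence over \((y,z)\). This is impossible, and the entry is zero.
\item For \(\omega_{13}\omega_{12}\), an intermediate triple has the form \((v,y',z)\), so \(y'\) is algebraic over \((x,y)\). Now \(x'\) is algebraic over \((y,y')\), and \(z\) is algebraic over \((x,x')\). So \(z\) is algebraic over \((x,y)\). This is impossible, and the entry is zero.
\item For \(\omega_{23}\omega_{12}\), an intermediate triple has the form \((x'',v,z)\). The argument of (c), with \(x''\) in place of \(y'\), shows that the entry is zero.
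\end{enumerate}
Hence \(E'_{12}E_{13}=0\). Let \(I(E)\subseteq F_{x'}\) be the sum of the images of the maps \((1\otimes\xi)E\), where \(\xi\) runs over the linear forms on \(F_{z'}\). We have proved that
\begin{equation}\label{eq:kill}
E'\bigl(I(E)\otimes F_y\bigr)=0.
\end{equation}

\emph{Irreducibility.} Suppose that some exotic entry is nonzero, and fix a generic point \(x'\). The sum of the spaces \(I(E)\), over all exotic quadruples of the form \((x,z;x',z')\), is nonzero and stable under the stabiliser of \(x'\). It therefore equals \(F_{x'}\). Choose finitely many such quadruples \((x_i,z_i;x',z'_i)\) whose spaces \(I(E_i)\) span \(F_{x'}\).

Choose \(y\in X(\KK)\) transcendental over all the \(x_i\) and \(z_i\). By transitivity on generic pairs, there is an exotic quadruple \((x',y;x'',y')\) with nonzero entry \(E'\). Every triple \((x_i,y,z_i)\) is generic, so \eqref{eq:kill} holds for each \(E_i\). This gives \(E'=0\), a contradiction.
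\end{proof}

\subsection{The alternative}

\begin{theorem}\label{thm:alternative}
Let \(M\) be aperiodic. Suppose that \(d\ge3\), or that \(d=2\) and \(X\) has no exotic quadruple. Then \(H\) is finite modulo scalars or contains \(S(M)\).
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:exotic} and Lemma~\ref{lem:trivial}, there are scalars \(\alpha,\beta\) such that \(\widetilde\Omega-\alpha-\beta\,\sw\) vanishes on \(\IC(\cE_2)\). If \(M\) is not symmetric, then \(\cQ_0=0\), so \(\Omega=\alpha+\beta\,\sw\). If \(M\) is symmetric, then \(\Omega-\alpha-\beta\,\sw\) is a multiple of the projection onto the summand \(\delta_c\) of \(V\otimes V\). This projection has kernel \(\ker B\), and its image is spanned by the tensor dual to \(B\).

Let \(\Gamma\) be \(\GL(V)\) in the first case and the full isometry group of \(B\) in the second. In both cases \(\Omega\) is \(\Gamma\)-invariant. Since \(\fh\) is the smallest subspace of \(\End(V)\) with \(\Omega\in\fh\otimes\fh\), it is stable under \(\Gamma\). It is also contained in \(\Qlb\oplus\mathfrak s\), where \(\mathfrak s=\operatorname{Lie}S(M)\).

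For \(N=1\) there is nothing to prove. For \(N\ge2\), the space \(\mathfrak s\) is a nontrivial irreducible representation of \(\Gamma\); this includes the cases \(\Gamma=\mathrm O_2\) and \(\Gamma=\mathrm O_4\). Hence \(\fh\) consists of scalars or contains \(\mathfrak s\).
\end{proof}

\section{Excluding finite monodromy}\label{sec:finite}

\subsection{Supports of sheaves with finite monodromy}

\begin{proposition}\label{prop:finite}
Let \(P\) be a non-negligible geometrically simple perverse sheaf on \(G\), pure of weight zero, with support \(Y\). Suppose that \(\garith(P)\) is finite, of exponent \(e\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(a\ge1\) is prime to \(p\,|G(k)|\) and \(a\equiv1\bmod e\), then \([a]Y=Y\).
\item There is a prime \(a\ne p\) such that every point of \(Y(\kb)\) has order prime to \(a\).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Conjugating the Fourier coefficients.} The character of the representation \(P\) of \(\garith(P)\) is annihilated by a nonzero polynomial \(R\in\mathbb Z[T]\) with all roots in \(\mathbb Q(\mu_e)\). So \(R([P])=0\) in the Grothendieck ring of the Tannakian category. Negligible sheaves have generically vanishing Fourier coefficients. Hence \(R(\widehat P(\chi))=0\), and \(\widehat P(\chi)\in\mathbb Q(\mu_e)\), for \(\chi\) in a generic set \(\cX\).

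Let \(a\) be as in (i). Let \(\sigma\) be an automorphism of \(\Qlb\) which raises every root of unity of order prime to \(a\) to its \(a\)-th power. It fixes \(\mathbb Q(\mu_e)\). We restrict \(n\) to be congruent to \(1\) modulo the order of Frobenius on the finite group \(G[a](\kb)\). Then \(G(k_n)[a]=G(k)[a]=0\), so \([a]\) is bijective on \(G(k_n)\).

Put \(u(g)=t_P(ag)\) and \(v(g)=\sigma(t_P(g))\). Then
\[
\widehat u(\chi^a)=\widehat P(\chi),\qquad\widehat v(\chi^a)=\sigma\bigl(\widehat P(\chi)\bigr),
\]
and these agree for \(\chi\in\cX\). Lemma~\ref{lem:mass}(ii), applied with \(\iota\) and with \(\iota\sigma\), controls the remaining characters. By Plancherel's formula,
\begin{equation}\label{eq:uv}
\|u-v\|\longrightarrow0.
\end{equation}

(i) The function \(u\) is supported on \([a]^{-1}Y\). If \(Y\cap[a]^{-1}Y\) were a proper subset of \(Y\), then Lemma~\ref{lem:mass}(i), applied with \(\iota\sigma\), would contradict \eqref{eq:uv}. So \([a]Y\subseteq Y\), and equality holds because \([a]\) is finite.

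(ii) By (F4), the values of \(t_P\) lie in a number field \(L\). Choose a multiple \(m\) of \(e\) with \(L\cap\mathbb Q^{\mathrm{ab}}\subseteq\mathbb Q(\mu_m)\). Choose a prime \(a\equiv1\bmod m\) larger than \(p\), than \(|G(k)|\) and than the Tannakian dimension \(N_P\) of \(P\). We can then take \(\sigma\) to fix \(L\), so that \(v=t_P\). By \eqref{eq:uv},
\[
\sum_g t_P(ag)\overline{t_P(g)}\longrightarrow1.
\]
Write \(P=\IC(\cL)\). By (i), Lemma~\ref{lem:mass}(i) and (F1), there is a nonzero geometric morphism \([a]^*\cL\to\cL\) on a dense open subset of \(Y\). As \(\cL\) is irreducible and the ranks agree, it is an isomorphism.

Let \(h\in G[a](\kb)\) stabilise \(Y\). Then \([a]^*\cL\) is generically invariant under translation by \(h\), so \(\delta_h*P\cong P\). Taking determinants in the Tannakian category gives \(N_Ph=0\), and so \(h=0\). Hence \(Y\cap(Y+h)\ne Y\) for every nonzero \(h\in G[a](\kb)\), and \([a]:Y\to Y\) is generically injective. It is also finite and unramified, so it is birational and induces an automorphism of the normalisation \(\widetilde Y\).

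This automorphism is defined over \(k\) and permutes each finite set \(\widetilde Y(k_n)\), for all \(n\ge1\). So every \(y\in Y(\kb)\) satisfies \(a^jy=y\) for some \(j\ge1\), and has order prime to \(a\).
\end{proof}

\subsection{The identity component}
Let \(d\ge2\) and let \(M\) be aperiodic. Extending \(k\) does not change \(H\). We may therefore assume that the irreducible constituents of \(\End(V)\) under \(\widetilde H=\garith(M)\) are geometrically simple. Lemma~\ref{lem:square}, with \(M'=M^\vee\), then shows that
\begin{equation}\label{eq:support}
\text{every \(\widetilde H\)-constituent of \(\mathfrak{sl}(V)\) has support }Y^-=\overline{X-X}.
\end{equation}

\begin{theorem}\label{thm:lie}
Let \(d\ge2\), let \(M\) be aperiodic, and suppose that \(G\) is not unipotent. Then \(H^0\) acts irreducibly on \(V\). Consequently \(H\supseteq S(M)\) under the hypotheses of Theorem~\textup{\ref{thm:alternative}}.
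\end{theorem}

\begin{proof}
Suppose that \(\widetilde H^0\) acts reducibly. Then it has nonzero invariants in \(\mathfrak{sl}(V)\), so \(\widetilde H\) acts on some constituent \(P\) of \(\mathfrak{sl}(V)\) through a finite group. By \eqref{eq:support} and Proposition~\ref{prop:finite}(ii), there is a prime \(a\ne p\) such that all points of \(Y^-(\kb)\) have order prime to \(a\). These points generate \(G(\kb)\), which is therefore a torsion group with no element of order \(a\). This forces \(G\) to be unipotent, a contradiction.

So \(\widetilde H^0\) acts irreducibly. Its centre consists of scalars, so its derived group also acts irreducibly. By (F3), this derived group lies in \(H^0\). For \(N\ge2\) this excludes the finite alternative, and for \(N=1\) the group \(S(M)\) is trivial.
\end{proof}

\begin{theorem}\label{thm:vector}
Let \(G=\mathbb G_a^d\) with \(d\ge3\), let \(X\) have degree \(D\), and let \(M\) be aperiodic. If \(p>\max(D^2,2N+1)\), then \(H\supseteq S(M)\).
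\end{theorem}

\begin{proof}
Otherwise \(N\ge2\) and \(H\) is finite modulo scalars. For \(h\in H\), the commutator with \(h\) maps the connected group \(\widetilde H^0\) into the finite group \(H\cap\SL(V)\), so it is trivial. By Schur's lemma, \(\widetilde H^0\) consists of scalars. Hence \(\Gamma=(\Qlb^\times\widetilde H)\cap\SL(V)\) is finite, and by (F5) it has a normal abelian Sylow \(p\)-subgroup \(A\).

Since \(\dim\End(V)^A\ge N\ge2\), the group \(\widetilde H\) acts on some constituent of \(\mathfrak{sl}(V)\) through a finite group of order prime to \(p\). By \eqref{eq:support} and Proposition~\ref{prop:finite}(i), \(Y^-\) is stable under multiplication by \(\mathbb F_p^\times\). It contains \(0\) and has degree at most \(D^2<p\). So it contains the line through \(0\) and any of its points, and is a cone.

Let \(x,y\) be general points of \(X\), with tangent vectors \(v_x,v_y\). The tangent plane of \(Y^-\) at \(x-y\) contains \(v_x\), \(v_y\) and \(x-y\). Hence any two tangent lines of \(X\) meet in \(\mathbb P^d\). Such lines are all coplanar or all concurrent. They are not coplanar, because \(d\ge3\). If they pass through one point, the projection from this point is nonconstant and inseparable on \(X\). Its degree is at most \(D<p\), which is a contradiction.
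\end{proof}

\section{Equidistribution and ray class characters}\label{sec:ray}

\subsection{Weyl sums}
Let \(M_1,\dots,M_s\) be sheaves as in the introduction, with spaces \(V_i\) of dimensions \(N_i\). In this section \(H\subseteq\prod_i\GL(V_i)\) denotes the geometric group of their direct sum. For generic \(\chi\), the space \(V_{i,\chi}=H^0_c(G_{\kb},M_i\otimes\cL_\chi)\) is pure of weight zero and of dimension \(N_i\). Its Frobenius eigenvalues define a class \(\Theta_{i,\chi}\) of \(\mathrm U(N_i)\), and we put \(\Theta_\chi=(\Theta_{i,\chi})_i\).

Every irreducible representation of \(\prod_i\GL(V_i)\) can be written with Schur functors as
\[
\Lambda=\bigotimes_i\mathbb S_{\lambda_i}(V_i)\otimes\mathbb S_{\mu_i}(V_i^\vee).
\]
Let \(K_\Lambda\) be the direct summand cut out by the corresponding Young idempotents in the \(*_!\)-convolution of \(|\lambda_i|\) copies of each \(M_i\) and \(|\mu_i|\) copies of each \(M_i^\vee\). It represents \(\Lambda\) in the Tannakian category. By the K\"unneth formula,
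\begin{equation}\label{eq:K-Lambda}
\widehat{K_\Lambda}(\chi)=\Tr\Lambda(\Theta_\chi)
\end{equation}
whenever, for each \(i\), the cohomology of \(M_i\otimes\cL_\chi\) with and without supports agrees, is concentrated in degree zero and has dimension \(N_i\).

\begin{proposition}\label{prop:vertical}
If \(\cX\) is a generic set of such characters, then
\[
\frac1{|G(k_n)|}\sum_{\chi\in\cX(k_n)}\Tr\Lambda(\Theta_\chi)=\Tr(\Fr^n\mid\Lambda^H)+O(q^{-n/2}).
\]
\end{proposition}

\begin{proof}
The complex \(K_\Lambda\) and the pure perverse sheaf representing \(\Lambda\) have the same generic Fourier coefficients. The terms of the sum are bounded, so \eqref{eq:K-Lambda} and Lemma~\ref{lem:average} give the assertion.
\end{proof}

\subsection{The group of a generalized Jacobian}\label{subsec:jac}
From now on the hypotheses are those of Theorem~C, without the additional assumption of part (ii). We take \(G=J\) and \(U=C\setminus\fm\), and we let \(\varphi(x)=[x]-\mathfrak d\) be the Abel--Jacobi map. It is a closed immersion, and the differences of points of its image \(X\) generate \(J\) \cite{Serre,FFKSidon}. Let \(\cF_i\) be the middle extension sheaf of \(\rho_i\) on \(U\), and put \(M_i=\varphi_*\cF_i[1](\frac12)\).

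\begin{lemma}\label{lem:good}
Let \(\rho\) be one of the \(\rho_i\), of rank \(r\). Outside a proportion at most \(r\deg\fm/(q-1)+|J(k)|^{-1}\) of the characters \(\chi\in\widehat J(k)\), the following holds. The cohomology of \(M\otimes\cL_\chi\) with and without supports agrees, is concentrated in degree zero and has dimension \(N(\rho)\), and
\[
L(\rho\otimes\chi,T)=\det(1-q^{1/2}T\Theta_\chi).
\]
\end{lemma}

\begin{proof}
By class field theory, at most one \(\chi\) is exceptional. Let \(x\in\fm\), and let \(W\) be an irreducible constituent of the restriction of \(\rho\) to the inertia group at \(x\). Call \(\chi\) bad for \((x,W)\) if \(m_x=1\) and \(W\otimes\chi\) is trivial, or if \(m_x\ge2\) and \(W\otimes\chi\) has break less than \(m_x-1\).

The quotient of two characters that are bad for \((x,W)\) has conductor less than \(m_x\) at \(x\). It is thus a character of \(J_{\fm'}(k)\), where \(\fm'\) is \(\fm\) minus the closed point below \(x\). As \(\deg\fm\ge2\), the kernel of \(J\to J_{\fm'}\) is a connected linear group of positive dimension. It has at least \(q-1\) rational points. There are at most \(r\deg\fm\) pairs \((x,W)\), which gives the stated proportion.

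Let \(\chi\) be neither bad nor exceptional. At each \(x\in\fm\), the representation \(\rho\otimes\chi\) has no inertia invariants, and its breaks are the numbers \(\max(m_x-1,\lambda_{x,j})\). So the cohomology on \(U\), with or without supports, equals that of the middle extension on \(C\). The trace formula and the Grothendieck--Ogg--Shafarevich formula give the \(L\)-function and the dimension \eqref{eq:N}.
\end{proof}

We let \(\cX(k_n)\) be the set of characters of \(J(k_n)\) for which the conclusion holds for every \(i\). This is a generic set, and Theorem~C(i) follows. Note that \(N_i\ge2g-2+\deg\fm\ge1\).

\begin{proposition}\label{prop:jac}
Each \(M_i\) is aperiodic, and \(\ggeom(M_i)\supseteq S(M_i)\). Under the assumption of Theorem~C\textup{(ii)}, \(H\supseteq\prod_i\SL(V_i)\).
\end{proposition}

\begin{proof}
\emph{Additive relations.} We recall the argument of \cite{FFKSidon}. Suppose that two distinct divisors \([x]+[y]\) and \([x']+[y']\) on \(U\) have the same ray class. Their difference is the divisor of a nonconstant function \(f\equiv1\bmod\fm\), so \(\deg\fm\le\deg f\le2\). Since \(d\ge2\), we get \(g\ge1\) and \(\deg f=2\). If \(g=1\), then \(\deg\fm=2\) and \([x]+[y]\) is linearly equivalent to \(\fm\). If \(g\ge2\), then \(C\) is hyperelliptic and \([x]+[y]\) lies in its hyperelliptic pencil. In neither case is \((x,y)\) generic.

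Thus every quadruple has \(\{x',y'\}=\{x,y\}\). So there is no exotic quadruple and no nonzero translation preserves \(X\). Theorem~\ref{thm:lie} now gives the first assertion. Under the assumption of Theorem~C(ii) there are no such pairs of divisors at all. Hence \(X\ne c-X\) for every \(c\), and \(S(M_i)=\SL(V_i)\).

\emph{Independence.} Let \(i\ne j\), and apply Lemma~\ref{lem:square} to \(M_i*_!M_j\). We have \(\cQ_0=0\), and the generic stalk of \(\cE\) is
\[
(F_{i,x}\otimes F_{j,y})\oplus(F_{i,y}\otimes F_{j,x}).
\]
The two summands are irreducible and non-isomorphic under the stabiliser of \((x,y)\). They are exchanged by an automorphism which fixes \(x+y\). So \(\cE\) is irreducible, and \(V_i\otimes V_j\) is an irreducible representation of \(H\). Therefore \(\Hom_H(\End V_i,\End V_j)\) is one-dimensional.

It follows that the nonzero \(H\)-modules \(\mathfrak{sl}(V_i)\) are irreducible and pairwise non-isomorphic. The derived Lie algebra of \(H\) is a submodule of their direct sum which surjects onto each of them. It is therefore the whole sum.
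\end{proof}

\subsection{Uniformity}

\begin{proposition}\label{prop:uniform}
For every irreducible representation \(\Lambda\) of \(\prod_i\GL(V_i)\),
\[
\frac1{|J(k)|}\sum_{\chi\in\cX(k)}\Tr\Lambda(\Theta_\chi)=\Tr(\Fr\mid\Lambda^H)+O_{\mathsf c,\Lambda}(q^{-1/2}).
\]
\end{proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of \(\mathsf c\) and \(\Lambda\).

\emph{Betti numbers.} Up to a shift and a twist, the stalk \((K_\Lambda)_0\) is a direct summand of the compactly supported cohomology of
\[
Z=\Bigl\{(x,y)\in U^a\times U^b:\sum_i\varphi(x_i)=\sum_j\varphi(y_j)\Bigr\}
\]
with coefficients in an exterior product of sheaves \(\cF_i\) and their duals. Here \(a\) and \(b\) are bounded.

Over \(\kb\), embed \(C\) in projective space by a line bundle of degree \(2g+1\). Since \(U^d\to J\) is dominant, every point of \(J\) is a difference of two points in its image. So \(\mathfrak d\) is represented by a difference of effective divisors on \(U\) of bounded degree. The condition defining \(Z\) then asserts the existence of a quotient of two forms of bounded degree which has a prescribed divisor on \(C\) and is congruent to \(1\) modulo \(\fm\). By elimination of quantifiers, \(Z\) is defined by boundedly many equations and inequations of bounded degree, uniformly in the characteristic.

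By \cite[Sections~6--7]{QST}, such a variety and its projections to \(U\) have bounded complexity. So do the \(\cF_i\), whose ranks and conductors are bounded. Bounded complexity is preserved by these pull-backs and by tensor products, and it bounds the sum of the Betti numbers. Hence \((K_\Lambda)_0\) has bounded total dimension.

By the Grothendieck--Ogg--Shafarevich and K\"unneth formulas, the same is true of \(R\Gamma_c(J_{\kb},K_\Lambda\otimes\cL_\chi)\) for every \(\chi\). In particular, \(\widehat{K_\Lambda}(\chi)\) is bounded when \(\chi\) is exceptional for none of the \(M_i\).

\emph{Power sums.} If \(M_i\) has an exceptional character over some \(k_n\), that character is unique. It is therefore Frobenius invariant, and comes from a character of \(J(k)\) by the norm. So there is a set \(\mathcal Z\subseteq\widehat J(k)\), with at most \(s\) elements, whose lifts are exactly the characters over each \(k_n\) that are exceptional for some \(M_i\). Put
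\[
R_n=\sum_{\substack{\chi\in\widehat J(k_n)\\ \text{not exceptional}}}\widehat{K_\Lambda}(\chi)-|J(k_n)|\Tr(\Fr^n\mid\Lambda^H).
\]
By orthogonality of characters,
\[
\begin{aligned}
R_n={}&|J(k_n)|\Bigl(\Tr\bigl(\Fr^n\mid(K_\Lambda)_0\bigr)-\Tr(\Fr^n\mid\Lambda^H)\Bigr)\\
&-\sum_{\chi\in\mathcal Z}\Tr\bigl(\Fr^n\mid R\Gamma_c(J_{\kb},K_\Lambda\otimes\cL_\chi)\bigr).
\end{aligned}
\]
The sum of the Betti numbers of \(J\) is at most \(4^d\). Hence \(R_n=\sum_jc_j\alpha_j^n\) for distinct numbers \(\alpha_j\) and nonzero integers \(c_j\), with \(\sum_j|c_j|\) bounded.

Proposition~\ref{prop:vertical} and Lemma~\ref{lem:good} give \(R_n=O(q^{n(d-1/2)})\), with a constant that may depend on all the data. So the rational function \(\sum_nR_nT^n\) has no pole in the disc \(|T|<q^{1/2-d}\), and \(|\alpha_j|\le q^{d-1/2}\) for every \(j\). Thus \(|R_1|\le q^{d-1/2}\sum_j|c_j|\). Finally, divide by \(|J(k)|\ge(\sqrt q-1)^{2d}\), and remove the non-exceptional characters outside \(\cX(k)\) using Lemma~\ref{lem:good}.
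\end{proof}

Under the assumption of Theorem~C(ii), Proposition~\ref{prop:jac} gives \(\Lambda^H=0\) whenever \(\dim\Lambda>1\). This completes the proof of Theorem~C. The next result covers the remaining pairs \((C,\fm)\).

\begin{theorem}\label{thm:hyper}
Let \(s=1\), and let \(\Lambda\) be an irreducible representation of \(\GL(V)\) on which the scalars act trivially. The main term in Proposition~\textup{\ref{prop:uniform}} is \(\dim\Lambda^{S(M)}\) if \(S(M)\) is special linear or symplectic. If \(S(M)\) is orthogonal, it is \(m_++\varepsilon m_-\). Here \(m_+\) and \(m_-\) are the multiplicities in \(\Lambda\) of the trivial and determinant characters of \(\mathrm O(V,B)\), and \(\varepsilon\in\{0,1,-1\}\) is independent of \(\Lambda\).
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:lie}, \(S(M)\) acts irreducibly and is the derived group of \(H^0\). So it is normalised by \(\garith(M)\). In the first two cases its normaliser is \(\Qlb^\times S(M)\), and Frobenius acts trivially on \(\Lambda^H=\Lambda^{S(M)}\).

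In the orthogonal case the normaliser is \(\Qlb^\times\mathrm O(V,B)\). So \(\garith(M)\) acts trivially on the \(\mathrm O(V,B)\)-invariants. On the determinant-isotypic part it acts through a character \(\eta\) with \(\eta^2=1\), independent of \(\Lambda\). Take \(\varepsilon=0\) if \(\eta\) is nontrivial on \(H\), and \(\varepsilon=\eta(\Fr)\) otherwise.
\end{proof}

\subsection{The variance of primes}\label{subsec:variance}

\begin{proof}[Proof of Corollary~D]
Here \(J(k)=(k[t]/Q)^\times\), \(d=\deg Q\ge2\) and \(\deg\fm\ge3\). The support of \(\fm\) has at least two points, so \(J\) is not unipotent. Choose \(\mathfrak d\) to be the class of a suitable uniformiser at infinity, so that the characters of \(J(k)\) are the Dirichlet characters modulo \(Q\), evaluated on monic polynomials.

By hypothesis, no nontrivial character is exceptional. So for \(\chi\ne1\) the trace formula gives
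\[
\sum_{\deg f=\nu}\Lambda_\rho(f)\chi(f)=-q^{\nu/2}\Tr(\Fr^\nu\mid V_\chi),
\]
and the last trace is \(O_{\mathsf c}(1)\). By orthogonality and Theorem~C(i),
\[
\sum_A|\Psi(A)-\overline\Psi|^2=\frac{q^\nu}{|J(k)|}\sum_{\chi\in\cX(k)}|\Tr\Theta_\chi^\nu|^2+O_{\mathsf c}(q^{\nu-1}).
\]
The function \(\theta\mapsto|\Tr\theta^\nu|^2\) is a virtual character of \(\mathrm{PU}(N)\), with integral \(\min(\nu,N)\). Theorem~C(ii) now gives the result.
\end{proof}

\section{Examples and sharpness}\label{sec:examples}

\begin{remark}[Mixed character sums]
In \eqref{eq:mixed}, let the rational functions \(f_i\) be multiplicatively independent modulo constants, and let the \(g_j\) be polynomials of distinct degrees prime to \(p\). Suppose that together they generate \(k(x)\). Then no nontrivial character of \(\mathbb G_m^a\) and no nonzero additive polynomial on \(\mathbb G_a^b\) is constant on the image curve \(X\). So \(X-X\) generates \(\mathbb G_m^a\times\mathbb G_a^b\).

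Suppose also that no nontrivial automorphism of \(\mathbb P^1_{\kb}\) multiplies every \(f_i\) by a constant and shifts every \(g_j\) by a constant. Then every \(M\) supported on \(X\) is aperiodic. If \(a\ge1\) and \(a+b\ge3\), Theorem~B(i) applies to every \(\cF\), in every characteristic.
\end{remark}

\begin{remark}[Two parameters]
For \(G=\mathbb G_a^d\), the group \(H\) is the geometric monodromy group of the Fourier transform of \(M\). Let \(\chi_2\) be the quadratic character, and consider the sums \(\sum_x\chi_2(x)\psi(ux^7+vx)\) on \(\mathbb G_a^2\). After extracting a seventh root of \(u\), they are a twist of a pull-back of the family with \(u=1\). For large \(p\), that family has monodromy group \(G_2\subset\SO_7\) \cite[Theorem~9.1.1]{ESDE}. So Theorem~A does not extend to \(d=2\).
\end{remark}

\begin{remark}[The finite alternative]
The sums \(\sum_x\psi(ux+vx^{p+1}+wx^{p^2+1})\) come from an aperiodic sheaf on \(\mathbb G_a^3\) with \(N=p^2\). The associated Artin--Schreier curves are supersingular \cite{GV}, and the monodromy group is finite. So the first alternative of Theorem~A occurs in every characteristic.
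\end{remark}

\begin{remark}[Periodic sheaves]\label{rem:periodic}
If \(\delta_h*M\cong M\) with \(h\ne0\), then over \(\kb\) the simple sheaf \(M\) descends along the cyclic \'etale covering \(G\to G/\langle h\rangle\). This step decreases the order of the stabiliser of the support, which is finite for \(d\ge2\). After finitely many steps, \(M\) is exhibited as the pull-back of an aperiodic sheaf by an isogeny.
\end{remark}

\end{document}
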